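\documentclass[12pt,leqno]{article}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\def\R{\mathbb R} \def\d{\mathrm d} \def\e{\mathrm e} \def\vv{\varepsilon}
\def\Ric{\operatorname{Ric}} \def\Hess{\operatorname{Hess}}
\def\vol{\operatorname{vol}} \def\tr{\operatorname{tr}} \def\RCD{\mathrm{RCD}}

\title{\bf Menger Spaces, Waists and Lipschitz Transport under the Curvature-Dimension Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Every closed manifold of dimension $d\ge3$ with $\Ric>-K$ is shown to be arbitrarily close to a Ricci limit space of essential dimension $d$ and topological dimension two. The value two is the least possible, and for $d\ge5$ the space is locally a Menger compactum. As applications, Gromov's waist inequality fails under a positive lower Ricci bound in every codimension $k\ge3$, and the curvature-dimension condition provides no Lipschitz transport from the sphere, a Gaussian space or the Wiener space. Both failures persist when the constants may depend on the dimension.
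\end{abstract}

\section{Introduction}

Let $M$ be a compact connected Riemannian manifold of dimension $d$ whose boundary is empty or convex, and let $L=\Delta+\nabla V$ for a smooth function $V$. For $K\in\R$ and $n>d$, the Bakry-Emery condition \cite{BE} reads
\begin{equation}\label{CD}
\frac12L|\nabla f|^2-\langle\nabla Lf,\nabla f\rangle\ge-K|\nabla f|^2+\frac1n(Lf)^2,\qquad f\in C^\infty(M).
\end{equation}
In terms of the metric $g$, it says that
\begin{equation}\label{CD'}
\Ric^p(g,V):=\Ric_g-\Hess_gV-\frac1p\,\d V^2\ge-Kg,\qquad p=n-d.
\end{equation}
F.-Y. Wang \cite{W} characterized (\ref{CD}) by gradient and Harnack inequalities for the semigroup of $L$, and derived spectral and transportation estimates from it. Characterizations of this kind need no smooth structure. Together with optimal transport they lead to the class of $\RCD(-K,n)$ metric measure spaces \cite{EKS}. This class contains $(M,g,\e^V\vol)$ whenever (\ref{CD'}) holds \cite{Ha}, and it is closed under measured Gromov-Hausdorff convergence \cite{EKS,GMS}.

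So (\ref{CD}) forces the analysis of $L$ to resemble that of a model space. We ask whether this resemblance has a geometric cause. Three forms of the question are the following.
\begin{enumerate}
\item[(a)] An $\RCD(-K,n)$ space is rectifiable, and at almost every point its tangent space is $\R^d$ for a single integer $d$, the \emph{essential dimension} \cite{MN,BS}. How small can its topological (covering) dimension be?
\item[(b)] Gromov's waist inequality \cite{Gr} extends the concentration of measure on the sphere to higher codimension. Does it hold under a lower Ricci bound, as it does in codimension one?
\item[(c)] A uniformly log-concave measure on $\R^d$ is a Lipschitz image of the Gaussian measure \cite{Ca}, and so inherits its functional inequalities. Does (\ref{CD}) with $K<0$ provide such a map, with a Lipschitz constant depending only on $K$ and $n$?
\end{enumerate}
In this paper we answer (a), and deduce negative answers to (b) and (c).

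Concerning (a), a non-collapsed Ricci limit space is a topological manifold near its regular points \cite{CC}. Hupp, Naber and Wang \cite{HNW} found collapsed limits without any manifold point. Zhou \cite{Zh} then obtained, for each $d\ge3$, limits homeomorphic to a $d$-manifold with a dense family of disjoint balls removed. These contain spheres of dimension $d-1$. See \cite{BD} for essential dimension two.

We call $(X',\rho',\mu')$ an \emph{$\vv$-part} of a compact metric measure space $(X,\rho,\mu)$ if $X'$ is a closed $\vv$-dense subset of $X$, the distance $\rho'$ induces the subspace topology, and
$$|\rho'-\rho|\le\vv\ \text{ on }X'\times X',\qquad\|\mu'-\mu\|_{\rm var}\le\vv.$$
Such spaces converge to $X$ in the measured Gromov-Hausdorff sense as $\vv\to0$. Let ${\bf M}^2$ be the two-dimensional Menger compactum. It is obtained by dividing $[0,1]^5$ into $3^5$ equal cubes, keeping those which meet a two-dimensional face of $[0,1]^5$, and iterating. It contains a copy of every compact metric space of dimension at most two.

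\begin{thm}\label{T}
Let $B$ be a closed connected Riemannian manifold of dimension $d\ge3$ with $\Ric>-K$. For any $n>d$ and $\vv>0$ there is an $\vv$-part $(X,\rho,\mu)$ of $B$ with the following properties.
\begin{enumerate}
\item[$(1)$] $X$ is an $\RCD(-K,n)$ space of essential dimension $d$. With the measures normalized, it is the measured Gromov-Hausdorff limit of closed Riemannian manifolds of dimension $d+2$ with $\Ric>-K$.
\item[$(2)$] The topological dimension of $X$ is $2$.
\item[$(3)$] If $d\ge5$, then $X$ is locally homeomorphic to ${\bf M}^2$. If moreover $B$ is simply connected, then $X$ is homeomorphic to ${\bf M}^2$.
\end{enumerate}
\end{thm}

Thus the single compactum ${\bf M}^2\subset\R^5$ carries positively curved Ricci limit structures of every essential dimension $d\ge5$.

We first apply the theorem to (b). Write $B(x,r)$ for closed balls and $A_r$ for the closed $r$-neighborhood of a set $A$. Let $\mu$ be the normalized volume of the sphere $S^m$. The waist theorem \cite{Gr,Me} states that for $k\le m$, every continuous $f:S^m\to\R^k$ has a fiber with
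\begin{equation}\label{WS}
\mu\big(f^{-1}(y)_r\big)\ge\mu\big((S^{m-k})_r\big)\ge c_mr^k,\qquad r\in(0,1),
\end{equation}
where $c_m>0$. For $k=1$ the same lower bound holds on every closed $m$-manifold with $\Ric\ge m-1$, by the L\'evy-Gromov inequality.

Next, let $w_k(M)$ be the Urysohn width, that is, the infimum of all $r$ such that $M$ maps continuously to a $k$-dimensional polyhedron with fibers of diameter at most $r$. Perelman \cite{Pe} proved that under non-negative sectional curvature, $\vol(M)$ and $w_0(M)\cdots w_{m-1}(M)$ agree up to factors depending only on $m=\dim M$.

\begin{cor}\label{C1}
For each $m\ge5$ there is a constant $C_m$ such that for any $r\in(0,1)$ one can find a closed connected $m$-manifold $M$ with $\Ric\ge m-1$ and normalized volume $\mu$ satisfying:
\begin{enumerate}
\item[$(1)$] $\mu(B(x,2r))\le C_mr^{m-2}$ for all $x\in M$;
\item[$(2)$] there is a smooth map $f:M\to\R^3$ each of whose fibers is covered by three balls of radius $r$, so that
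$$\sup_{y\in\R^3}\mu\big(f^{-1}(y)_r\big)\le3C_mr^{m-2};$$
\item[$(3)$] $w_2(M)\le r$ and $w_0(M)\cdots w_{m-1}(M)\le C_mr^{m-4}\vol(M)$.
\end{enumerate}
\end{cor}

Hence, for $k\ge3$ and $m\ge k+3$, no constant $c_m>0$ makes the lower bound $c_mr^k$ in (\ref{WS}) valid under $\Ric\ge m-1$. Perelman's theorem does not extend to Ricci curvature either. The case $k=2$ of (b) is not decided here.

We turn to (c). Contractions from model spaces onto manifolds were proposed by E. Milman \cite{Mi}. Aryan \cite{Ar} gave spectral obstructions to Lipschitz constant one, and Dudarov and Mikulincer \cite{DM} gave a weighted plane, with $n=\infty$, which is not a Lipschitz image of the planar Gaussian measure. An infinite-dimensional source leaves much more freedom, as the Brownian transport map of \cite{MS} shows. The next result covers this source, arbitrary constants, and unweighted manifolds of fixed dimension.

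\begin{cor}\label{C2}
For any $m\ge6$ and $C>0$ there is a closed connected $m$-manifold with $\Ric\ge m-1$ whose normalized volume is not the image, under a $C$-Lipschitz map, of any of the following measures:
\begin{enumerate}
\item[$(1)$] the normalized volume of $S^m$;
\item[$(2)$] the standard Gaussian measure $\gamma_N$ on $\R^N$, for any $N$;
\item[$(3)$] the Wiener measure, the Lipschitz constant being taken along the Cameron-Martin space.
\end{enumerate}
\end{cor}

Finally, the dimension in Theorem \ref{T}(2) cannot be lowered. This follows easily from a theorem of J. Wang \cite{JW}, and completes the answer to (a).

\begin{prp}\label{P}
An $\RCD(-K,n)$ space with $n<\infty$ and essential dimension at least $2$ has topological dimension at least $2$.
\end{prp}

\section{Proofs}

The main step is to remove a tube around an arbitrary submanifold of codimension three, keeping (\ref{CD'}) and making the new boundary totally geodesic. The cost in $K$ is zero and the cost in $n$ is arbitrarily small. The step can be repeated infinitely often, and later tubes may cut through the boundaries of earlier ones.

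Several ingredients have precedents. The model in Lemma \ref{L1} is a weighted relative of the necks of Sha and Yang \cite{SY} and Anderson \cite{An}. Opening a small cone angle and iterating over scales is the scheme of \cite{HNW,Zh}. Codimension three is familiar from scalar curvature surgery \cite{GL}, and weighted surgeries are studied in \cite{RT}. The time change (\ref{TC}) is treated in \cite{St} and is used to absorb negative curvature in \cite{CMT}. Replacing a weight by small spheres goes back to \cite{Lo}.

We shall use two formulas. Since $(a+b)^2/(p+q)\le a^2/p+b^2/q$,
\begin{equation}\label{SUB}
\Ric^{p+q}(g,V+W)\ge\Ric^q(g,W)-\Hess_gV-\frac1p\,\d V^2.
\end{equation}
Next, let $g'=\e^{2\psi}g$ and $V'=V-(d-2)\psi$, so that $\e^{V'}\vol_{g'}=\e^{2\psi}\e^V\vol_g$. The rules for a conformal change give
$$\Ric_{g'}-\Hess_{g'}V'=\Ric_g-\Hess_gV-(L\psi)g+2\,\d\psi\,\d V-(d-2)\,\d\psi^2.$$
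Hence, by Young's inequality, for $p'>p$ there is $C_0=C_0(d,p,p')$ such that
\begin{equation}\label{TC}
\Ric^{p'}(g',V')\ge\Ric^p(g,V)-\big(L\psi+C_0|\nabla\psi|^2\big)g.
\end{equation}

To handle corners we use reflections. Let $(\hat X,g)$ be a closed connected Riemannian $d$-manifold with commuting isometric involutions $\tau_1,\dots,\tau_J$, $J\ge0$. Suppose that the fixed set of $\tau_i$ is a closed hypersurface $H_i$ dividing $\hat X$ into two closed halves $\hat X_i^\pm$, which are exchanged by $\tau_i$ and preserved by every other $\tau_l$. Put $X=\bigcap_i\hat X_i^+$, and let $V$ be a smooth function on $X$, on which no symmetry is imposed. We call $(X,g,V)$ a \emph{$p$-chamber} if
$$\Ric^p(g,V)>-Kg\quad\text{on }X,$$
and equip it with its intrinsic distance and the measure $\e^V\vol_g$.

The walls $H_i$ are totally geodesic and mutually orthogonal, so $X$ is a manifold with corners. Every orbit of the group generated by the $\tau_i$ meets $X$ exactly once. The resulting folding map $\pi:\hat X\to X$ preserves lengths. Thus the intrinsic distance of $X$ is the restriction of that of $\hat X$.

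Choose smooth functions $s_i$ which are positive on $\hat X_i^+\setminus H_i$, equal to the signed distance near $H_i$, and invariant under $\tau_l$ for $l\ne i$. Then $\xi:=\sum_l\nabla s_l$ satisfies
\begin{equation}\label{XI}
\d s_i(\xi)=1\quad\text{on }H_i.
\end{equation}
In particular, the flow of $\xi$ pushes $X$ into its interior.

\begin{lem}\label{L1}
Let $\alpha\in(0,1)$ and $q>0$. There are $R\ge4$ and smooth functions $\phi,W,u$ of $r\in[1,\infty)$ such that on $P=[1,\infty)\times S^2$, with $g_P=\d r^2+\phi^2g_{S^2}$:
\begin{enumerate}
\item[$(1)$] $0<\phi\le\alpha r$ and $W\le0$, while $\phi=\alpha r$, $W=0$ and $u=\sqrt r$ for $r\ge R$;
\item[$(2)$] $\phi$ and $u-(r-1)^2$ are constant near $r=1$;
\item[$(3)$] $\Ric^q(g_P,W)\ge0$ and $\Delta u+\langle\nabla W,\nabla u\rangle>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $b_0\in(0,\frac12]$ with $3qb_0\le\alpha^{-2}-1$, and let $\delta=\min\{1,qb_0/12\}$. Take $T>0$ and a smooth function $a:[0,\infty)\to[0,1+\delta]$ such that $a=0$ near $0$, $a=1$ on $[T,\infty)$, $|\dot a|\le\delta$, and
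$$\int_t^\infty(a-1)\ge0,\qquad t\ge0.$$
It suffices to let $a$ rise slowly to $1+\delta$, stay there long enough, and then descend slowly to $1$. Let $b$ be smooth and non-increasing, with $b=b_0$ on $[0,T]$ and $b=0$ on $[T+1,\infty)$. With $t=\log r$, set
$$\phi=\alpha r\exp\Big[-\int_t^\infty(a-1)\Big],\qquad W=-q\int_t^\infty b,\qquad R=\max\{4,\e^{T+1}\}.$$
Then $r\phi'/\phi=a$ and $rW'=qb$. The radial and spherical eigenvalues of $\Ric^q(g_P,W)$ are
\begin{align*}
-\frac{2\phi''}\phi-W''-\frac{W'^2}q&=\frac1{r^2}\big\{2(a-a^2-\dot a)+q(b-b^2-\dot b)\big\},\\
-\frac{\phi''}\phi+\frac{1-\phi'^2}{\phi^2}-\frac{W'\phi'}\phi&=\frac1{r^2}\Big\{(a-a^2-\dot a)+\frac{r^2}{\phi^2}-a^2-qab\Big\}.
\end{align*}
We have $a-a^2-\dot a\ge-3\delta$ and $a^2\le1+3\delta$. The first bracket is therefore at least $-6\delta+qb_0/2\ge0$ for $t\le T$. It is non-negative for $t\ge T$ since $a=1$ and $\dot b\le0$ there. The second bracket is at least $\alpha^{-2}-1-6\delta-2qb_0\ge0$.

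Finally, choose a smooth $F$ with $F'>0$, equal to $2(r-1)\phi^2\e^W$ near $r=1$ and to $\alpha^2r^{3/2}/2$ for $r\ge R$. Define $u$ by $u'=F/(\phi^2\e^W)$ and $u(R)=\sqrt R$. Then $\Delta u+\langle\nabla W,\nabla u\rangle=F'/(\phi^2\e^W)>0$.
\end{proof}

\begin{lem}\label{L2}
Let $(X,g,V)$ be a $p$-chamber, let $Y\subset\hat X$ be a non-empty closed submanifold of codimension $3$ invariant under all $\tau_i$, and let $r$ be the distance to $Y$. For any $p'>p$ and $\vv>0$ there are $\lambda\in(0,\vv)$, a metric $g'$ and a function $V'\le V+\vv$ on $X'=X\cap\{r\ge\lambda\}$ such that $(X',g',V')$ is a $p'$-chamber and an $\vv$-part of $X$.
\end{lem}

\begin{proof}
We insert the model of Lemma \ref{L1} in the normal directions. This creates curvature errors of order $r^{-1}$, which a time change outweighs by a gain of order $r^{-3/2}$.

\paragraph{The construction.} Fix $r_0$ such that the normal exponential map identifies $\{r<3r_0\}$ with a disc bundle over $Y$. Given $y_0\in Y$, take normal coordinates $y$ on $Y$ centered at $y_0$ and a local orthonormal frame of the normal bundle, with connection form $\mathcal A$. In the corresponding Fermi coordinates $(y,z)\in\R^{d-3}\times\R^3$ we have $r=|z|$. Put $\theta=z/r$, let $g_Y$ be the pull-back of the metric of $Y$, and let
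$$\sigma=|\d\theta+\mathcal A\theta|^2,\qquad\bar g=g_Y+|\d z+\mathcal Az|^2=g_Y+\d r^2+r^2\sigma.$$
These tensors do not depend on the choices made. The metric $\bar g$ is smooth and agrees with $g$ along $Y$, so
\begin{equation}\label{GG}
-Cr\bar g\le g-\bar g\le Cr\bar g.
\end{equation}

Let $q=(p'-p)/2$. Let $\zeta:[0,\infty)\to[0,1]$ be smooth, with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. We shall choose, in this order,
$$\beta\in(0,1),\qquad r_1\in(0,r_0/2),\qquad\alpha\in[1/2,1),\qquad\lambda\in(0,r_1/R),$$
where $R,\phi,W,u$ are given by Lemma \ref{L1} for $\alpha$ and $q$. Define
$$\phi_*(r)=\begin{cases}\lambda\phi(r/\lambda),&\lambda\le r\le r_1,\\ \big(1-(1-\alpha)\zeta(r/r_1)\big)r,&r\ge R\lambda.\end{cases}$$
Both expressions equal $\alpha r$ on $[R\lambda,r_1]$. On $D=\{r\ge\lambda\}\subset\hat X$ set
\begin{align*}
&G=g_Y+\d r^2+\phi_*^2\sigma+\big(1-\zeta(r/2\lambda)\big)(g-\bar g),\\
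&W_*=W(r/\lambda),\qquad\psi=-\beta\,\zeta(r/r_0)\sqrt\lambda\,u(r/\lambda),
\end{align*}
extended by $G=g$ and $W_*=\psi=0$ outside the tube. Note that $G=g$ for $r\ge2r_1$, and that $\psi=-\beta\zeta(r/r_0)\sqrt r$ for $r\ge R\lambda$. Finally, let
$$g'=\e^{2\psi}G,\qquad V'=V+W_*-(d-2)\psi.$$

We have $r/2\le\phi_*\le r$ for $r\ge R\lambda$, and $c(\alpha,q)r\le\phi_*\le r$ for $r\le R\lambda$, with $c(\alpha,q)>0$. So (\ref{GG}) gives
\begin{equation}\label{CMP}
(1-o(1))(g_Y+\d r^2+\phi_*^2\sigma)\le G\le(1+o(1))g\quad\text{on }\{\lambda\le r\le2r_1\}.
\end{equation}
Here $o(1)$ is as small as we wish if $r_1$ is small and, once $\alpha$ is fixed, $\lambda$ is small. In particular, $G$ is a Riemannian metric.

The metric $g'$ is built from $g$, $Y$ and functions of $r$, so it is invariant under all $\tau_i$. Near $r=\lambda$, by Lemma \ref{L1}(2), $G$ is a product metric and $\psi$ is an even function of $r-\lambda$. Hence $g'$ extends smoothly to the double $\hat X'$ of $D$. The $\tau_i$ and the reflection of the double exhibit $X'$ as an intersection of halves of $\hat X'$, as required.

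\paragraph{The curvature bound.} Let $L_*=\Delta_G+\nabla^G(V+W_*)$. By (\ref{TC}) it suffices to show that
$$Q:=\Ric^{p+q}(G,V+W_*)-\big(L_*\psi+C_0|\nabla\psi|_G^2\big)G+K\e^{2\psi}G$$
is positive definite on $X'$, where $C_0=C_0(d,p+q,p')$.

Pull all tensors back by the dilation $(y,z)\mapsto(sy,sz)$. On any compact subset of $\{z\ne0\}$, we have in the $C^2$ norm and uniformly in $y_0$,
\begin{equation}\label{DIL}
\begin{split}
&s^{-2}g_Y=|\d y|^2+O(s),\qquad\sigma=|\d\theta|^2+O(s),\\
&s^{-2}(g-\bar g)=O(s),\qquad V=V(y_0)+O(s).
\end{split}
\end{equation}
Here $V$ has been extended smoothly to $\hat X$.

At a point with $R\lambda\le r\le r_1$, use (\ref{DIL}) with $s$ equal to the value of $r$ there. Then $W_*=0$, and $s^{-2}G$ is within $O(s)$ of $|\d y|^2+\d r^2+\alpha^2r^2g_{S^2}$. This model has $\Ric\ge0$ and $\Delta\sqrt r=\frac34r^{-3/2}$. Scaling back, we find
\begin{align*}
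&\Ric^{p+q}(G,V)\ge-Cr^{-1}G,\\
&-L_*\psi\ge\beta\Big(\frac34r^{-3/2}-Cr^{-1/2}\Big),\qquad|\nabla\psi|_G^2\le C\beta^2r^{-1}.
\end{align*}
Therefore
\begin{equation}\label{Q1}
Q\ge\Big(\frac34\beta r^{-3/2}-C_1r^{-1}\Big)G,\qquad R\lambda\le r\le r_1.
\end{equation}
The models with $\alpha\in[\frac12,1]$ form a compact family, so $C_1$ is independent of all four parameters.

For $\lambda\le r\le R\lambda$, use (\ref{DIL}) with $s=\lambda$. Now $\lambda^{-2}G$ is within $O(\lambda)$ of $|\d y|^2+g_P$. By Lemma \ref{L1}(3) and (\ref{SUB}),
\begin{equation}\label{Q2}
Q\ge\big(c_2\beta\lambda^{-3/2}-C_2\lambda^{-1}\big)G,\qquad\lambda\le r\le R\lambda,
\end{equation}
where $c_2,C_2>0$ may depend on $\alpha$ but not on $\lambda$.

On $\{r\ge r_1\}$ the tensor $Q$ does not involve $\lambda$. As $\alpha\to1$ it converges there uniformly to
$$Q_0=\Ric^{p+q}(g,V)-\big(L\psi_0+C_0|\nabla\psi_0|^2\big)g+K\e^{2\psi_0}g,\qquad\psi_0=-\beta\zeta(r/r_0)\sqrt r.$$
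Near $Y$ we have $L\sqrt r=\frac34r^{-3/2}+O(r^{-1/2})$ and $|\nabla\sqrt r|^2=1/(4r)$. Hence $L\psi_0+C_0|\nabla\psi_0|^2\le C\beta$ on all of $X\setminus Y$, and
$$Q_0\ge\Ric^p(g,V)+Kg-C\beta g\quad\text{on }X\setminus Y.$$

We now fix the parameters. Take $\beta$ so small that $Q_0>0$ on $X\setminus Y$. Take $r_1$ so small that the right side of (\ref{Q1}) is positive for $r\le r_1$. Take $\alpha$ so close to $1$ that $Q>0$ on $X\cap\{r\ge r_1\}$. Take $\lambda$ so small that the right side of (\ref{Q2}) is positive. Then $Q>0$ on $X'$. Each of $\beta,r_1,\lambda$ may be taken as small as we like when its turn comes.

\paragraph{Distances and measures.} For small $\beta$ and $\lambda$ the function $\psi$ is uniformly small. Since $W_*\le0$, this gives $V'\le V+\vv$. The new measure is $\e^{2\psi}\e^{V+W_*}\vol_G$. It is $\e^{2\psi}$ times the old one for $r\ge2r_1$, and by (\ref{CMP}) it is at most twice the old one elsewhere. So the two measures are close in variation. Also, $X'$ is $\lambda$-dense in $X$.

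By folding, it remains to compare the intrinsic distance $\rho_G$ of $(D,G)$ with the distance $\rho_g$ of $\hat X$. Let $\Theta:D\to\hat X$ move points along normal geodesics, replacing $r$ by $\vartheta(r)$. Here $\vartheta$ is continuous, vanishes on $[0,2r_1]$, is affine on $[2r_1,\sqrt{r_1}]$, and equals $r$ for $r\ge\sqrt{r_1}$. By (\ref{GG}) and (\ref{CMP}), $\Theta^*g\le(1+o(1))G$. Since $\Theta$ moves points by at most $2r_1$,
$$\rho_g\le(1+o(1))\rho_G+4r_1.$$

For the converse, fix a small $s>0$ before choosing $r_1$. Cover $\{r\ge s\}$ by finitely many balls of radius $s/2$ centered in this set. As $Y$ has codimension $3$, any two centers can be joined by a path which avoids $Y$ and is minimizing up to an error $s$. For small $r_1$, these paths and balls lie in $\{r\ge2r_1\}$, where $G=g$. Every point of $D$ is joined to $\{r\ge s\}$ by a radial segment of $G$-length at most $2s$. Hence $\rho_G\le\rho_g+10s$. In particular, $D$ and $\hat X'$ are connected, and the proof is finished.
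\end{proof}

\begin{lem}\label{L3}
A $p$-chamber with $p\le1$ is an $\RCD(-K,d+p)$ space. With the measures normalized, it is the measured Gromov-Hausdorff limit of closed connected $(d+2)$-manifolds with $\Ric>-K$.
\end{lem}

\begin{proof}
We first round the corners and then replace the weight by small two-spheres.

\paragraph{Convex subdomains.} Replace $g$ by $\exp[-2\vv\sum_ls_l]\,g$. For small $\vv>0$ this preserves the strict curvature bound, and it changes distance and measure arbitrarily little. We keep the functions $s_i$ and the field $\xi$.

The old Hessian of $s_i$ vanishes on $H_i$. So, by (\ref{XI}), the new one is negative definite on $TH_i$. Consequently there is $c>0$ such that for all large $\Lambda$,
$$\Lambda\,\d s_i^2-\Hess s_i\ge cg\quad\text{and}\quad\d s_i(\xi)\ge\frac12\qquad\text{on }X\cap\{s_i\le c\}.$$
Thus $\chi=2\sum_i\e^{-\Lambda s_i}$ satisfies, on $X$,
\begin{equation}\label{CHI}
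\Hess\chi\ge\big(c\Lambda\chi-C\Lambda^2\e^{-c\Lambda}\big)g,\qquad\d\chi(\xi)\le-\frac\Lambda2\chi+C\Lambda\e^{-c\Lambda}.
\end{equation}
For large $\Lambda$, the set $\Omega=\{x\in X:\chi\le1\}$ lies in the interior of $X$ and has smooth convex boundary, along which $\xi$ points inward. If $J=0$, then $\Omega=X$.

For fixed small $t>0$, the time $t$ flow of $\xi$ is $(1+Ct)$-Lipschitz and maps $X$ into $\Omega$ once $\Lambda$ is large. So $\Omega$ is connected, and $(\Omega,g,\e^V\vol)\to X$ as $\Lambda\to\infty$. These spaces are $\RCD(-K,d+p)$, and the first assertion follows by stability.

Put $\eta=\e^V(1-\chi)$ and $h=\sqrt\eta$ on $\Omega$. By (\ref{SUB}), (\ref{CHI}) and $p\le1$, for large $\Lambda$,
\begin{equation}\label{H}
\Ric-\frac{2\Hess h}h=\Ric^2(g,\log\eta)\ge\Ric^1(g,V)+\frac{\Hess\chi}{1-\chi}>-Kg
\end{equation}
on $\{\eta>0\}$. Moreover, $\eta1_\Omega\to\e^V$ in $L^1(X)$ as $\Lambda\to\infty$. It therefore suffices to fix $\Lambda$ and approximate $(\Omega,g,\eta\vol)$.

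\paragraph{Closed manifolds.} For $\delta\in(0,1)$ let
\begin{equation}\label{MD}
M_\delta=\{(x,z)\in\Omega\times\R^3:\ |z|^2=\delta^2\eta(x)\},
\end{equation}
with the metric induced by the product. Since $\d\eta\ne0$ on $\partial\Omega$, this is a closed connected smooth manifold of dimension $d+2$.

Over $\{\eta>0\}$ write $z=\delta h\theta$ with $\theta\in S^2$, and put
$$\omega=\sqrt{1+\delta^2|\nabla h|^2},\qquad w=h^2\omega^2=\eta+\frac{\delta^2}4|\nabla\eta|^2.$$
The unit normal is $\nu=(-\delta\nabla h,\theta)/\omega$. The tangent space is the orthogonal sum of the two spherical directions and the lifts $\hat v=(v,\delta\,\d h(v)\theta)$ of vectors $v\in T\Omega$. The second fundamental form and the Ricci tensor respect this splitting. The spherical principal curvatures equal $k=1/(\delta\sqrt w)$, and on lifts the second fundamental form is $A=-\delta\Hess h/\omega$.

By the Gauss equation, the spherical Ricci eigenvalue is $k(k+\tr A)$, and
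\begin{equation}\label{GA}
\begin{split}
\Ric_{M_\delta}(\hat v,\hat v)={}&\Ric(v,v)-\bar R(\hat v,\nu,\nu,\hat v)+\frac{2\,\d h(v)^2-\Hess\eta(v,v)}w\\
&+\big((\tr A)A-A^2\big)(\hat v,\hat v).
\end{split}
\end{equation}
Here $\bar R$ is the curvature tensor of the product, and the fraction is $2kA(\hat v,\hat v)$.

On $T\partial\Omega$ we have $-\Hess\eta=\e^V\Hess\chi>0$. Since $\d h^2=\d\eta^2/(4\eta)$, there are $c,\eta_0\in(0,1)$ such that $\d h^2-\Hess\eta\ge cg$ on $\{0<\eta\le\eta_0\}$. On this set $A\ge0$, so the last term of (\ref{GA}) is non-negative and
$$\Ric_{M_\delta}(\hat v,\hat v)\ge(c/w-C)|\hat v|^2.$$
The coefficient exceeds $|K|+1$ if we decrease $\eta_0$ and then take $\delta$ small.

On $\{\eta\ge\eta_0\}$, both $A$ and the $\Omega$-component of $\nu$ are $O(\delta)$. So (\ref{GA}) converges there uniformly to the left side of (\ref{H}). The spherical eigenvalue tends to $\infty$ uniformly, because $\tr A\ge-C\delta$ and $w$ is bounded. Thus, for small $\delta$, $\Ric_{M_\delta}>-K$ with a uniform margin on a dense set, and hence everywhere.

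The projection $M_\delta\to\Omega$ is $1$-Lipschitz, and its fibers have diameter at most $\pi\delta\max h$. It sends the volume to $4\pi\delta^2\sqrt{\eta w}\,\vol$, and $\sqrt{\eta w}\to\eta$ uniformly. Any path in $\Omega$ can be pushed slightly by the flow of $\xi$ into a fixed compact subset of $\{\eta>0\}$, where $\omega\to1$. The short flow lines used for this lift with additional length $O(\delta)$, since $h$ is monotone along them near $\partial\Omega$. Hence $M_\delta\to(\Omega,g,\eta\vol)$ after normalization.
\end{proof}

We also need the following known results, in which $\dim$ is the topological dimension.
\begin{enumerate}
\item[(A)] A compact metric space $X$ has $\dim X\le2$ if every continuous map $X\to\R^3$ is a uniform limit of continuous maps omitting $0$. If a separable metric space has $\dim X\le1$, every continuous map from a closed subset to $S^1$ extends to $X$ \cite[Chapter VI]{HW}.
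\item[(B)] Among $\RCD(-K,n)$ spaces, $n<\infty$, the essential dimension is lower semicontinuous under measured Gromov-Hausdorff convergence \cite{Ki}.
\item[(C)] In such a space, for any $x$ and $R>0$ there is $r>0$ such that loops in $B(x,r)$ are contractible in $B(x,R)$ \cite{JW}.
\item[(D)] Let $X$ be a compact, locally path connected metric space with $\dim X=2$ and the property in (C). Suppose that any two continuous maps $[0,1]^2\to X$ can be uniformly approximated by maps with disjoint images. Then $X$ is locally homeomorphic to ${\bf M}^2$. If $X$ is also connected and simply connected, it is homeomorphic to ${\bf M}^2$ \cite{Be}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{T}]
Fix $0<p_0<p_1<\cdots<\min\{1,n-d\}$. Let $(f_j)_{j\ge1}$ be dense in $C(B;\R^3)$, and let $(\mathcal O_j)_{j\ge1}$ be a base for the uniform topology on pairs of continuous maps $[0,1]^2\to B$.

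\paragraph{The induction.} We construct $p_j$-chambers $(X_j,g_j,V_j)$, with distances $\rho_j$ and measures $\mu_j$, such that $X_j$ is an $\vv_j$-part of $X_{j-1}$. We also construct increasing sets $E_j\subset\operatorname{int}X_j$, each a finite union of smooth images of $[0,1]^2$.

Start with $X_0=B$, $V_0=0$ and $E_0=\emptyset$. Take $\vv_1=\vv/4$, and once $X_j$ is known choose $\vv_{j+1}\in(0,\vv_j/2]$ such that
\begin{equation}\label{EP}
4\vv_{j+1}\le\rho_j(x,y)\quad\text{whenever }x,y\in X_j\text{ and }\rho_0(x,y)\ge1/j.
\end{equation}

Step $j$ has two parts. First, suppose that $d\ge5$ and that $\mathcal O_j$ contains a pair with values in $X_{j-1}$. Pushing it into the interior and using general position, we find in $\mathcal O_j$ a pair of smooth maps into $\operatorname{int}X_{j-1}$ with disjoint images. We add these images to $E_{j-1}$ to form $E_j$. In all other cases, $E_j=E_{j-1}$.

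Second, by smoothing and averaging, choose a smooth map $F_j:\hat X_{j-1}\to\R^3$, invariant under the reflections, with $|F_j-f_j\circ\pi|<1/j$. Its critical values and the set $F_j(E_j)$ are Lebesgue null. After subtracting a small constant, we may assume that $0$ belongs to neither set. Then $Y=F_j^{-1}(0)$ is an invariant closed submanifold of codimension $3$ which misses $E_j$. If it is empty, let $X_j=X_{j-1}$. Otherwise let $X_j$ be given by Lemma \ref{L2}, with a tube so thin that $E_j\subset\operatorname{int}X_j$. In both cases $F_j$ has no zero on $X_j$, and $V_j\le V_{j-1}+\vv_j\le\vv$.

\paragraph{The limit space.} Let $X=\bigcap_jX_j$. On $X\times X$ the distances $\rho_j$ converge uniformly to a continuous pseudo-distance $\rho$, with $|\rho-\rho_j|\le2\vv_{j+1}$. By (\ref{EP}), $\rho$ is a distance. By compactness it induces the topology which $X$ inherits from $B$. The measures $\mu_j$ converge in variation to a measure $\mu$ carried by $X$.

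Given $x_j\in X_j$, choose successively $x_{i+1}\in X_{i+1}$ with $\rho_i(x_i,x_{i+1})\le\vv_{i+1}$. For $l>i\ge j$,
$$\rho_i(x_i,x_l)\le2\vv_{i+1}+\rho_{i+1}(x_{i+1},x_l),$$
so $\rho_j(x_j,x_l)\le4\vv_{j+1}$. Every limit point of $(x_l)$ lies in $X$. Hence $X$ is a $4\vv_{j+1}$-part of $X_j$. In particular it is an $\vv$-part of $B$, and $X_j\to X$ in the measured Gromov-Hausdorff sense.

\paragraph{Proof of (1).} By Lemma \ref{L3}, stability and a diagonal argument, $X$ is $\RCD(-K,n)$ and is a limit of manifolds of the form (\ref{MD}). The measure $\mu$ has full support by the Bishop-Gromov inequality. By (B), the essential dimension of $X$ is at most $d$. Again by (B), every $\RCD(-K,n)$ space close enough to $B$ has essential dimension at least $d$. Since we may assume that $\vv$ is small, (1) follows.

\paragraph{Proof of (2).} Any continuous map $X\to\R^3$ extends to $B$. It is therefore a uniform limit of some of the maps $F_j|_X$, which omit $0$. By (A), $\dim X\le2$. Equality follows from Proposition \ref{P}, whose proof below is independent of the theorem.

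\paragraph{Proof of (3).} Let $d\ge5$. Any pair of continuous maps $[0,1]^2\to X$ lies in sets $\mathcal O_j$ of arbitrarily small diameter. For such $j$, step $j$ selected a pair in $\mathcal O_j$ with disjoint images, and these images lie in $E_j\subset X$. Moreover, $X$ is a geodesic space and satisfies (C). By (D), it is locally homeomorphic to ${\bf M}^2$.

Now let $B$ be simply connected. Removing a submanifold of codimension $3$ does not change the fundamental group, and $X_{j-1}\setminus Y$ deformation retracts radially onto $X_j$. So every $X_j$ is simply connected. By (C) and compactness, there is $s>0$ such that loops of diameter less than $s$ are contractible in $X$.

Given a loop in $X$, fill it by a disc in $X_j$, with $j$ large, and triangulate the disc finely. Move the interior vertices to nearby points of $X$, keep the boundary loop, and replace the other edges by minimizing geodesics of $X$. The boundary of each triangle is then a loop of diameter less than $s$. Hence the given loop is contractible in $X$, and (D) completes the proof.
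\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Let $d=m-2$ and $K=1-m$, and let $B$ be a fixed round $d$-sphere with $\Ric>m-1$. Take $X$ as in Theorem \ref{T} with $\vv<1$ small, and let $M$ be one of the manifolds (\ref{MD}) close to $X$. Balls of radius $2r$ in $B$ have volume at most $Cr^d$. So (1) holds once $M$ is close enough to $B$.

Since $\dim X=2$, there is a finite cover of $X$ by closed sets $S_i$ of diameter less than $r/2$, no four of which have a common point. By compactness, their $s$-neighborhoods have the same intersection property for some $s\in(0,r/2)$. We may assume that $M$ and $X$ lie in a common metric space, at Hausdorff distance less than $s/2$. The open sets
$$U_i=\{x\in M:\operatorname{dist}(x,S_i)<s/2\}$$
then cover $M$ and have diameter less than $r$, and no four of them have a common point. Let $(\varphi_i)$ be a subordinate smooth partition of unity. The associated map to the nerve shows that $w_2(M)\le r$.

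Choose points $v_i\in\R^3$ in general position. Four generic planes in $\R^3$ have no common point. Hence, for any four disjoint sets of at most three indices, the convex hulls of the corresponding $v_i$ have no common point. Put $f=\sum_i\varphi_iv_i$. Points $x$ at mutual distance at least $r$ have disjoint index sets $\{i:\varphi_i(x)>0\}$, so a fiber of $f$ contains at most three such points. This proves (2).

Finally, $w_0(M)$ and $w_1(M)$ are at most $\pi$ by Myers' theorem, and $w_2(M),\dots,w_{d-1}(M)$ are at most $r$. Since $\eta\le\e^{V_j}\le\e$, the projection of $M=M_\delta$ onto $\Omega$ gives $w_{d+1}(M)\le w_d(M)\le\pi\sqrt\e\,\delta$. On the other hand,
$$\vol(M)\ge4\pi\delta^2\int_\Omega\eta\,\d\!\vol\ge2\pi\delta^2\vol(B)$$
for a sufficiently close approximation. Thus (3) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
We may assume $C\ge1$. The Gaussian waist theorem \cite{Gr,Kl} states that for $N\ge3$, every continuous $F:\R^N\to\R^3$ has a fiber with
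$$\gamma_N\big(F^{-1}(y)_s\big)\ge\gamma_3(B(0,s)),\qquad s>0.$$
Let $M$ and $f$ be as in Corollary \ref{C1}. Suppose that $\nu$ is the image of the measure in (1) or (2) under a $C$-Lipschitz map $T$ into $M$. In case (2) we may assume $N\ge3$ by adding unused coordinates.

Apply (\ref{WS}) or the Gaussian waist theorem to $f\circ T$, with radius $r/C$. The map $T$ sends the $r/C$-neighborhood of $(f\circ T)^{-1}(y)$ into $f^{-1}(y)_r$. Therefore
\begin{equation}\label{LT}
c\,(r/C)^3\le3\sup_{x\in M}\nu(B(x,2r)),
\end{equation}
with $c>0$ depending only on $m$. For $\nu=\mu$ the right side is at most $3C_mr^{m-2}$. As $m\ge6$, this is impossible for small $r$, which proves (1) and (2).

For (3), identify the Wiener space with $(\R^{\mathbb N},\gamma_1^{\otimes\mathbb N})$, whose Cameron-Martin space is $\ell^2$. Suppose that a measurable map $T$ has law $\mu$, and that for each $v\in\ell^2$ we have $\rho(T(x+v),T(x))\le C|v|$ for almost all $x$. Let $\nu_N$ be the conditional law of $T$ given $(x_i)_{i>N}$. By Fubini's theorem, $\nu_N$ is almost surely a $C$-Lipschitz image of $\gamma_N$, so it satisfies (\ref{LT}). By backward martingale convergence and the zero-one law, $\nu_N\to\mu$ weakly almost surely. Since $M$ is compact and the balls are closed, (\ref{LT}) passes to the limit. This gives the same contradiction.
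\end{proof}

\begin{proof}[Proof of Proposition \ref{P}]
Suppose that $\dim X\le1$, and take a point $x$ with tangent space $\R^d$, $d\ge2$. By (A), every simple closed curve in $X$ is a retract of $X$, so it is not contractible in $X$. By (C), some neighborhood of $x$ therefore contains no simple closed curve.

In this neighborhood two points are joined by at most one arc, so small geodesic triangles are tripods. Hence any four points near $x$ satisfy the inequality for trees,
$$\rho_{12}+\rho_{34}\le\max\{\rho_{13}+\rho_{24},\ \rho_{14}+\rho_{23}\},\qquad\rho_{ij}=\rho(x_i,x_j).$$
This passes to the tangent space. But it fails in $\R^d$ when $x_1x_2$ and $x_3x_4$ are the diagonals of a square.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} M. T. Anderson, \emph{Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem,} Duke Math. J. 68 (1992), 67--82.

\bibitem{Ar} S. Aryan, \emph{Spectral obstructions to contracting transport maps,} preprint, 2026.

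\bibitem{BE} D. Bakry, M. Emery, \emph{Diffusions hypercontractives,} Lecture Notes in Math. 1123, 177--206, Springer, 1985.

\bibitem{Be} M. Bestvina, \emph{Characterizing $k$-dimensional universal Menger compacta,} Mem. Amer. Math. Soc. 71 (1988), no. 380.

\bibitem{BD} E. Bru\`e, Q. Deng, \emph{Topology of two-dimensional collapsed spaces with lower Ricci bounds,} arXiv:2606.19189.

\bibitem{BS} E. Bru\`e, D. Semola, \emph{Constancy of the dimension for $\RCD(K,N)$ spaces via regularity of Lagrangian flows,} Comm. Pure Appl. Math. 73 (2020), 1141--1204.

\bibitem{Ca} L. A. Caffarelli, \emph{Monotonicity properties of optimal transportation and the FKG and related inequalities,} Comm. Math. Phys. 214 (2000), 547--563.

\bibitem{CMT} G. Carron, I. Mondello, D. Tewodrose, \emph{Kato meets Bakry-\'Emery,} preprint, 2023.

\bibitem{CC} J. Cheeger, T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I,} J. Differential Geom. 46 (1997), 406--480.

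\bibitem{DM} W. Dudarov, D. Mikulincer, \emph{Geometric obstructions to Lipschitz transport between weighted Hessian $\mathrm{CD}(\kappa,\infty)$ manifolds,} preprint, 2026.

\bibitem{EKS} M. Erbar, K. Kuwada, K.-T. Sturm, \emph{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces,} Invent. Math. 201 (2015), 993--1071.

\bibitem{GMS} N. Gigli, A. Mondino, G. Savar\'e, \emph{Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows,} Proc. Lond. Math. Soc. 111 (2015), 1071--1129.

\bibitem{Gr} M. Gromov, \emph{Isoperimetry of waists and concentration of maps,} Geom. Funct. Anal. 13 (2003), 178--215.

\bibitem{GL} M. Gromov, H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature,} Ann. of Math. 111 (1980), 423--434.

\bibitem{Ha} B.-X. Han, \emph{Measure rigidity of synthetic lower Ricci curvature bound on Riemannian manifolds,} Adv. Math. 373 (2020), 107327.

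\bibitem{HNW} E. Hupp, A. Naber, K.-H. Wang, \emph{Lower Ricci curvature and nonexistence of manifold structure,} Geom. Topol. 29 (2025), 443--477.

\bibitem{HW} W. Hurewicz, H. Wallman, \emph{Dimension Theory,} Princeton University Press, 1941.

\bibitem{Ki} Y. Kitabeppu, \emph{A sufficient condition to a regular set being of positive measure on RCD spaces,} Potential Anal. 51 (2019), 179--196.

\bibitem{Kl} B. Klartag, \emph{Convex geometry and waist inequalities,} Geom. Funct. Anal. 27 (2017), 130--164.

\bibitem{Lo} J. Lott, \emph{Some geometric properties of the Bakry-\'Emery-Ricci tensor,} Comment. Math. Helv. 78 (2003), 865--883.

\bibitem{Me} Y. Memarian, \emph{On Gromov's waist of the sphere theorem,} J. Topol. Anal. 3 (2011), 7--36.

\bibitem{MS} D. Mikulincer, Y. Shenfeld, \emph{The Brownian transport map,} Probab. Theory Related Fields 190 (2024), 379--444.

\bibitem{Mi} E. Milman, \emph{Spectral estimates, contractions and hypercontractivity,} J. Spectr. Theory 8 (2018), 669--714.

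\bibitem{MN} A. Mondino, A. Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds,} J. Eur. Math. Soc. 21 (2019), 1809--1854.

\bibitem{Pe} G. Perelman, \emph{Widths of nonnegatively curved spaces,} Geom. Funct. Anal. 5 (1995), 445--463.

\bibitem{RT} P. Reiser, F. Tripaldi, \emph{Surgery and positive Bakry-\'Emery Ricci curvature,} preprint, 2024.

\bibitem{SY} J.-P. Sha, D. Yang, \emph{Positive Ricci curvature on the connected sums of $S^n\times S^m$,} J. Differential Geom. 33 (1991), 127--137.

\bibitem{St} K.-T. Sturm, \emph{Ricci tensor for diffusion operators and curvature-dimension inequalities under conformal transformations and time changes,} J. Funct. Anal. 275 (2018), 793--829.

\bibitem{W} F.-Y. Wang, \emph{Equivalent semigroup properties for the curvature-dimension condition,} Bull. Sci. Math. 135 (2011), 803--815; arXiv:1012.5686.

\bibitem{JW} J. Wang, \emph{$\RCD^*(K,N)$ spaces are semi-locally simply connected,} J. Reine Angew. Math. 806 (2024), 1--7.

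\bibitem{Zh} S. Zhou, \emph{Examples of Ricci limit spaces with infinite holes,} preprint, 2024.

\end{thebibliography}
\end{document}
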